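\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbH}{{\mathbb H}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbV}{{\mathbb V}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\Hom}{\operatorname{Hom}}
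\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\holim}{\operatorname*{holim}}
\newcommand{\red}{\mathrm{red}}

\title[Localizations, poset schemes and Du Bois singularities]
{Verdier localizations, poset schemes and Du Bois singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Lunts, the varieties with a categorical resolution by a
smooth poset scheme are the Du Bois varieties. We prove that outside a
closed subset of codimension at least four his resolution presents the whole
bounded derived category of coherent sheaves as a Verdier quotient. In
dimension at most three the existence of such a presentation therefore
characterizes Du Bois singularities. The bound is sharp: in every dimension
$n\geq 4$ we construct an isolated rational singularity which has no such
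presentation. In particular, the Bondal--Orlov localization conjecture fails
already for fourfolds.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Categorical resolutions and localizations}
All schemes are separated and of finite type over a field of characteristic
zero, and all direct and inverse images are derived. A {\it poset scheme}
$\cX=\{X_\alpha\}$ is a diagram of schemes indexed by a finite poset. It is
{\it smooth} if every $X_\alpha$ is smooth, and a morphism $\pi:\cX\to X$ to
a scheme is {\it proper} if every $X_\alpha\to X$ is proper. For smooth
$\cX$ one calls $\pi$ a {\it categorical resolution} if $\pi^*$ is fully
faithful on perfect complexes. This amounts to $\pi_*\cO_\cX=\cO_X$
\cite[Section 7]{Lu}. Our starting point is the main theorem of \cite{Lu}.

\begin{theo}[Lunts]\label{lunts}
A reduced scheme is Du Bois exactly when some smooth poset scheme is a
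categorical resolution of it.
\end{theo}

This theorem concerns perfect complexes. A singular scheme carries the larger
category $D^b(X)$ of bounded complexes with coherent cohomology, and one would
like to recover this category from the resolution as well.

\begin{defi}
A proper morphism $\pi:\cX\to X$ is a {\rm localization} if $\pi_*$ induces
an equivalence
$$D^b(\cX)/\Ker\pi_*\stackrel{\sim}{\longrightarrow}D^b(X).$$
\end{defi}

A localization with smooth source is a categorical resolution (Lemma
\ref{loc-is-res}). The converse is not formal, because $\pi^*$ does not
preserve bounded complexes. For usual resolutions it is the following
conjecture \cite[Section 5]{BO}, \cite[Conjecture 1.9]{Ef}.

\medskip
\noindent{\bf Conjecture} (Bondal--Orlov). A resolution of a variety with
rational singularities is a localization.
\medskip

The conjecture is known for resolutions with fibers of dimension at most one
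\cite{BKS}, for cones over projectively normal Fano manifolds \cite{Ef}, and
for quotient singularities \cite{PS}. Singularities of klt type are treated in
\cite{klt}. Mauri and Shinder \cite{MS} proved that the image of $\pi_*$
always generates $D^b(X)$. The closest result to ours is due to Shen and Sun
\cite{SS}, who proved the conjecture for quasi-projective threefolds.

For singularities which are not rational, Kuznetsov and Lunts \cite{KL}
constructed a categorical resolution of every scheme, and Efimov \cite{Ef}
showed that $D^b(X)$ is a quotient of a suitable resolution of this kind.
These resolutions are not poset schemes, and their existence imposes no
condition on $X$.

\subsection{Localizations by smooth poset schemes}
We strengthen Theorem \ref{lunts} as follows (=Theorem \ref{positive}).

\begin{theo}\label{A}
Let $X$ be a reduced scheme.

a) If $X$ is Du Bois, then there is a closed subset $N\subset X$ of
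codimension at least $4$ such that every cubical hyperresolution of $X$ is a
localization over $X\setminus N$.

b) If $X$ has a localization by a smooth poset scheme, then $X$ is Du Bois.
\end{theo}

\begin{cor}\label{corA}
A reduced scheme $X$ of dimension at most $3$ is Du Bois if and only if it has
a localization by a smooth poset scheme.
\end{cor}

Here $X$ need not be normal, irreducible or quasi-projective. One would hope
that Corollary \ref{corA} holds in all dimensions. We show that it does not,
and that the bound is optimal even among rational singularities (=Theorem
\ref{negative}).

\begin{theo}\label{B}
For every $n\geq4$ there is a complex affine variety $X$ of dimension $n$
with a single singular point, which is rational, such that no proper morphism
from a smooth poset scheme to $X$ is a localization.
\end{theo}

Rational singularities are Du Bois, so $X$ has a categorical resolution by a
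smooth poset scheme. Theorem \ref{B} applies in particular to the usual
resolutions of $X$. Together with \cite{SS} it shows that four is the smallest
dimension in which the Bondal--Orlov conjecture fails.

\subsection{Organization of the paper}
Part 1 contains the proof of Theorem \ref{A}. The direct image from a
hyperresolution of a threefold may have cohomological dimension $3$. We lower
it to $2$ by passing to a subcategory, glued in the spirit of \cite{KL}, with a
nonstandard t-structure. We then tilt once, as in the construction of perverse
coherent sheaves by Bridgeland \cite{Br} and Toda--Uehara \cite{TU}.

Part 2 contains the proof of Theorem \ref{B}. The obstruction is Nakayama's
lemma over a local ring with a nonzero idempotent proper ideal. This idea goes
back to Keller's counterexample to the telescope conjecture \cite{Ke}. The ring
we need is a variant of the one of S\k{a}siada and Cohn \cite{SC} and is
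constructed in the appendix. The main work is to realize its defining relation
on a nonreduced projective scheme of dimension three. We then turn this scheme
into an exceptional fiber by adapting a complete intersection construction of
Koll\'ar \cite{Ko2}.

\part{Localizations by poset schemes}

\section{Direct images and descent}

We use the notation of \cite{Lu}. A poset scheme $\cX$ has structure morphisms
$f_{\alpha\beta}:X_\alpha\to X_\beta$ for $\alpha\geq\beta$, and
$j_\alpha:X_\alpha\to\cX$ is the inclusion. A subset of the poset is open if it
is closed under going up. We write $D(\cX)$ for the derived category of
quasi-coherent sheaves. The subcategories $D^-(\cX)$ and $D^b(\cX)$ consist of
the bounded above, resp.\ bounded, complexes with coherent cohomology.

\subsection{Direct images}
Every $G\in D(\cX)$ is an iterated extension of objects $j_{\alpha*}M_\alpha$,
one for each $\alpha$: take a maximal $\alpha$ in the support of $G$, pass to
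the cone of $G\to j_{\alpha*}G_\alpha$, and repeat. If the $f_{\alpha\beta}$
are proper, then $G$ lies in $D^-$ (resp.\ $D^b$) if and only if all $M_\alpha$
do.

Let $\rho:\cX\to\cX'$ be a morphism over a map of posets $\tau$. Then
\begin{equation}\label{holim}
(\rho_*G)_{\alpha'}=\holim_{\tau(\gamma)\geq\alpha'}\,
(X_\gamma\to X'_{\alpha'})_*G_\gamma .
\end{equation}
This is the derived form of the formula in \cite[Section 6]{Lu}. It suffices to
check it for $G=j_{\alpha*}M$, where it is immediate. So $\rho_*$ has finite
cohomological amplitude and commutes with direct sums. It preserves coherence
if all the morphisms involved are proper. If $\tau$ is the projection of a
product to a factor, the limit may be taken over $\tau^{-1}(\alpha')$. In that
case we get the projection formula $\rho_*\rho^*G=G\otimes\rho_*\cO_\cX$.

\begin{lemma}\label{adjoint}
Let $\cX$ be a smooth poset scheme with proper structure morphisms, and let
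$j:\cZ\to\cX$ be its restriction to an open subset of the poset. Then $j_*$ has
a right adjoint which preserves $D^-$ and $D^b$.
\end{lemma}

\begin{proof}
The categories in question are compactly generated \cite[Section 4]{Lu}. So
$j_*$ and $j_{\beta*}$ have right adjoints $j^\times$ and $j_\beta^\times$ by
\cite[Theorem 4.1]{Ne}. By adjunction $j_\beta^\times j_{\alpha*}M$ equals
$f_{\beta\alpha}^!M$ if $\beta\geq\alpha$, and is zero otherwise. The schemes
being smooth, $f^!_{\beta\alpha}$ differs from $f^*_{\beta\alpha}$ by a shifted
line bundle, so it preserves $D^-$ and $D^b$. Induction on $\beta$ now shows
that all the $M_\beta$ attached to an object $G$ lie in $D^-$ (resp.\ $D^b$) if
and only if all $j_\beta^\times G$ do. The same criterion holds on $\cZ$, and
$j_\beta^\times j^\times=j_\beta^\times$ for $\beta$ in the open subset.
\end{proof}

\subsection{Descent}
For a scheme $T$ let $\bbH(T)$ be the complex of derived global sections of the
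Du Bois complex $\underline{\Omega}^0_T$. A functorial model is the
$h$-cohomology of the structure sheaf \cite{HJ}. It depends only on $T_\red$,
and it computes $H^\bullet(T,\cO_T)$ if $T$ is Du Bois, for instance if $T$ has
normal crossings. If $T'\to T$ is proper and is an isomorphism outside a closed
subscheme $T_1$ with preimage $T_1'$, then
\begin{equation}\label{blowup}
\bbH(T)=\bbH(T')\times^h_{\bbH(T_1')}\bbH(T_1).
\end{equation}
For a poset scheme put $\bbH(\cX)=\holim\bbH(X_\alpha)$.

\begin{defi}
A proper morphism $\cX\to X$ {\rm satisfies descent} if
$\bbH(T)\to\bbH(T\times_X\cX)$ is a quasi-isomorphism for every morphism
$T\to X$.
\end{defi}

Every reduced poset scheme indexed by $S$ has a cubical hyperresolution, which
is a smooth poset scheme indexed by $\square_r\times S$. Its part over each
element of $S$ is a cubical hyperresolution of the corresponding scheme
\cite[Expos\'e I, 2.14, 2.15]{GNPP}. A cubical hyperresolution of a scheme is
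assembled from squares as in \eqref{blowup}, and such squares are stable under
base change. Hence it satisfies descent.

\section{A criterion for localization}

Let $\pi:\cX\to X$ be a proper morphism from a poset scheme to a scheme.

\begin{lemma}\label{loc-is-res}
If $\pi$ is a localization, then $\cO_X\to\pi_*\cO_\cX$ is an isomorphism.
\end{lemma}

\begin{proof}
The object $\cO_\cX$ is left orthogonal to $\Ker\pi_*$, so morphisms out of it
do not change in the quotient. Thus for $G\in D^b(\cX)$
$$\Hom(\pi_*\cO_\cX,\pi_*G)=\Hom(\cO_\cX,G)=\Hom(\cO_X,\pi_*G).$$
Every object of $D^b(X)$ has the form $\pi_*G$, so Yoneda's lemma applies.
\end{proof}

\begin{defi}
An {\rm approximation} of $F\in D^b(X)$ is a morphism $\pi^*F\to G$ with
$G\in D^b(\cX)$ whose adjoint $F\to\pi_*G$ is an isomorphism.
\end{defi}

\begin{lemma}\label{criterion}
The morphism $\pi$ is a localization if and only if for all $F\in D^b(X)$ and
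$G_1\in D^b(\cX)$ every morphism $\pi^*F\to G_1$ factors through an
approximation of $F$.
\end{lemma}

\begin{proof}
Let $\pi$ be a localization and write $F\simeq\pi_*G_0$. The adjoint morphism
$F\to\pi_*G_1$ comes from a roof $G_0\leftarrow G\to G_1$ whose left arrow is
inverted by $\pi_*$. The resulting isomorphism $F\simeq\pi_*G$ gives the
required approximation.

Conversely, the existence of approximations makes $\pi_*$ essentially
surjective. Given $\phi:\pi_*G_1\to\pi_*G_2$, put $F=\pi_*G_1$ and factor the
morphism $\pi^*F\to G_1\oplus G_2$ adjoint to $(\mathrm{id},\phi)$ through an
approximation $G$. The roof $G_1\leftarrow G\to G_2$ lifts $\phi$. So the
functor on the quotient is full. A full triangulated functor which kills no
nonzero object is faithful.
\end{proof}

\begin{prop}\label{transfer}
Assume that $X$ has a localization $\pi':\cX'\to X$ with $\cX'$ smooth, and let
$\pi:\cX\to X$ satisfy descent. Then $\pi$ is a localization in each of the
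following cases:

a) $\cX$ is smooth and $\pi'$ satisfies descent;

b) $\cX$ is a single irreducible variety with rational singularities.
\end{prop}

\begin{proof}
Let $\cW$ be a cubical hyperresolution of $(\cX\times_X\cX')_\red$, with
projections $p$ and $p'$ to $\cX$ and $\cX'$. Descent for $\pi$, applied to
affine open subsets of the $X'_{\alpha'}$, gives $p'_*\cO_\cW=\cO_{\cX'}$. Hence
$p'_*p'^*=\mathrm{id}$. The functor $\Psi=p_*p'^*$ has finite amplitude because
$\cX'$ is smooth, and
$$\pi_*\Psi=\pi'_*,\qquad \Psi\pi'^*F=\pi^*F\otimes p_*\cO_\cW .$$

The morphism $\cO_\cX\to p_*\cO_\cW$ has a left inverse. In case a) it is an
isomorphism by symmetry. In case b) note that $\pi'$ is surjective by Lemma
\ref{loc-is-res}, so some $W_\gamma$ maps onto $\cX$. For a proper surjection
onto a variety with rational singularities, the structure sheaf splits off the
direct image of the structure sheaf (\cite{Kov}, \cite[Theorem 2.12]{Bh}). We
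compose this splitting with the restriction from $\cW$ to $W_\gamma$.

So any $\phi:\pi^*F\to G_1$ with $F$ and $G_1$ bounded extends to
$\Psi\pi'^*F$. The extension factors through $\Psi\tau^{\geq m}\pi'^*F$ for
$m\ll0$. By Lemma \ref{criterion} the morphism $\pi'^*F\to\tau^{\geq m}\pi'^*F$
factors through an approximation $G$. Then $\phi$ factors through
$\pi^*F\to\Psi G$, which is an approximation since $\pi_*\Psi=\pi'_*$.
\end{proof}

\section{A t-structure on a poset scheme}

\begin{defi}\label{tame}
A proper morphism $\pi:\cX\to X$ is {\rm tame} if there is a full triangulated
subcategory $\cT\subset D^-(\cX)$ with a t-structure such that

1) the inclusion of $\cT$ has a right adjoint preserving bounded complexes;

2) the heart is noetherian, $\cT^{\geq0}\subset D^b(\cX)$, and
$\cT^{\leq0}\subset D^{\leq c}(\cX)$ for some $c$;

3) $\pi^*D^{\leq0}(X)\subset\cT^{\leq0}$ and
$\pi_*\cT^{\leq0}\subset D^{\leq2}(X)$.

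\noindent Here $D^{\leq m}$ refers to the standard t-structure on $D^-$.
\end{defi}

Condition 1) serves only to run an induction below. A proper morphism of schemes
with fibers of dimension at most two is tame, with $\cT=D^-$. The next
proposition thus includes the case of resolutions of threefolds settled in
\cite{SS}.

\begin{prop}\label{tilt}
A tame morphism with $\pi_*\cO_\cX=\cO_X$ is a localization.
\end{prop}

\begin{proof}
Truncations and cohomology objects on $\cX$ are taken in $\cT$. By 3) and
adjunction $\pi_*\cT^{\geq0}\subset D^{\geq0}(X)$. So on the heart the functors
$R^i=H^i\pi_*$ vanish unless $0\leq i\leq2$, and $R^2$ is right exact. For a
coherent sheaf $M$ on $X$ we have $\pi_*\pi^*M=M$ and
$\pi_*\tau^{<0}\pi^*M\in D^{\leq1}(X)$. Therefore $R^2(H^0\pi^*M)=0$.

Let $A$ be an object of the heart, and let $A'\subset A$ be maximal among the
subobjects with $R^2A'=0$. Then $M=R^0(A/A')$ is zero. Otherwise adjunction
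gives a nonzero morphism $H^0\pi^*M\to A/A'$. Its image is killed by $R^2$, and
the preimage of this image in $A$ contradicts maximality.

Now let $\phi:\pi^*F\to G_1$ be as in Lemma \ref{criterion}. Choose $m$ such
that $F\in D^{\geq m+2}(X)$ and $G_1\in D^{>m+c}(\cX)$. Apply the above to
$A=H^m\pi^*F$. We obtain a triangle
$$G'\to\pi^*F\to G,$$
where $G'$ is built from $\tau^{<m}\pi^*F$ and $A'[-m]$, and $G$ is built from
$(A/A')[-m]$ and $\tau^{>m}\pi^*F$. Then $\pi_*G'\in D^{\leq m+1}(X)$ and
$\pi_*G\in D^{\geq m+1}(X)$. The triangle $\pi_*G[-1]\to\pi_*G'\to F$ shows
that $\pi_*G'$ also lies in $D^{\geq m+2}(X)$, so it vanishes. By 2) the complex
$G$ is bounded and $\Hom(G',G_1)=0$. Hence $\pi^*F\to G$ is an approximation
through which $\phi$ factors.
\end{proof}

\begin{prop}\label{exist-tame}
For every reduced scheme $X$ there are a smooth poset scheme $\cX$, a morphism
$\pi:\cX\to X$ satisfying descent, and a closed subset $N\subset X$ of
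codimension at least $4$, such that $\pi$ is tame over every open subset of
$X\setminus N$.
\end{prop}

\begin{proof}
We use induction on the dimension, starting with the empty scheme.

\medskip\noindent{\bf Step 1. The poset scheme.}
Let $X_1$ be the reduced singular locus of $X$. Choose a resolution $f:Y\to X$
which is an isomorphism outside $X_1$ and for which $E=f^{-1}(X_1)_\red$ is a
normal crossing divisor. Let $\pi_1:\cS\to X_1$ and $N_1$ be given by
induction, and let $S$ be the poset of $\cS$. Let $N$ be the union of $N_1$ and
the locus where the fibers of $f$ have dimension at least $3$. It has
codimension at least $4$ because $f$ is birational.

Let $\cE$ be a cubical hyperresolution of $(E\times_{X_1}\cS)_\red$, indexed by
$\square_r\times S$, and let $g:\cE\to Y$ be the natural morphism. Descent for
$\pi_1$ gives $\bbH(T\times_X\cE)=\bbH(T\times_XE)$ for all $T\to X$, and also
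$g_*\cO_\cE=\cO_E$. Put
$$\cX=\{\,Y\longleftarrow\cE\longrightarrow\cS\,\}.$$
Its poset is $\{0\}\sqcup(\square_r\times S)\sqcup S$, with the additional
relations $(c,s)>0$, and $(c,s)>s'$ for $s\geq s'$. We have
$$\bbH(T\times_X\cX)=\bbH(T\times_XY)\times^h_{\bbH(T\times_X\cE)}
\bbH(T\times_X\cS),$$
so $\pi$ satisfies descent by \eqref{blowup}. From now on we restrict
everything to an open subset of $X\setminus N$, without changing notation.

\medskip\noindent{\bf Step 2. The subcategory.}
Let $i:Y\to\cX$ be the inclusion, $j:\cZ\to\cX$ its open complement, and
$q:\cZ\to\cS$ the retraction. By \eqref{holim} the functor $q_*$ is the
restriction to $\cS$, so $q_*q^*=\mathrm{id}$. Hence $j_*q^*$ is fully faithful.
It has finite amplitude and satisfies $\pi_*j_*q^*=\pi_{1*}$.

Let $\cT_1\subset D^-(\cX)$ be the image under $j_*q^*$ of the subcategory given
by induction, with its t-structure. By 1) for $\cS$ and Lemma \ref{adjoint}, the
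inclusion of $\cT_1$ has a right adjoint $\kappa$ which preserves bounded
complexes. Every $G\in D^-(\cX)$ fits in a triangle
\begin{equation}\label{triangle}
i_*i^!G\to G\to j_*j^*G,
\end{equation}
and $\Hom(i_*(-),j_*(-))=0$. Let $\cT$ consist of all $G$ with
$j_*j^*G\in\cT_1$. The inclusion $\cT_1\subset\cT$ has the left adjoint $j_*j^*$
and the right adjoint $\kappa$, and $i^!$ identifies $\cT/\cT_1$ with $D^-(Y)$.
By \cite[1.4.10]{BBD} we get a t-structure
\begin{align*}
\cT^{\leq0}&=\{G\in\cT\mid i^!G\in D^{\leq0}(Y),\ j_*j^*G\in\cT_1^{\leq0}\},\\
\cT^{\geq0}&=\{G\in\cT\mid i^!G\in D^{\geq0}(Y),\ \kappa G\in\cT_1^{\geq0}\}.
\end{align*}

\medskip\noindent{\bf Step 3. The conditions of Definition \ref{tame}.}
For $G\in D^-(\cX)$ let $G''$ be the cone of $\kappa j_*j^*G\to j_*j^*G$. It is
right orthogonal to $\cT$. The fiber of $G\to G''$ lies in $\cT$, and it is
bounded if $G$ is. This proves 1).

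The bound on $\cT^{\leq0}$ follows from \eqref{triangle}. If $G\in\cT^{\geq0}$,
then $i^!G$ and $\kappa G$ are bounded. Applying $\kappa$ to \eqref{triangle} we
see that $j_*j^*G$ is bounded, hence so is $G$. Let $A_1\subset A_2\subset\dots$
be subobjects of an object $A$ of the heart. The functor $i^!$ is exact on
hearts, and the sheaves $i^!A_l$ stabilize from some $l_0$ on. The quotients
$A_l/A_{l_0}$ are then subobjects of $H^0\kappa(A/A_{l_0})$ in the heart of
$\cT_1$, so they stabilize. This proves 2).

Let $F\in D^{\leq0}(X)$. Then $j_*j^*\pi^*F\in\cT_1^{\leq0}$ by induction. By
\eqref{holim} the object $i^!\pi^*F$ is the fiber of
$f^*F\to g_*g^*f^*F=f^*F\otimes\cO_E$. So it equals
$f^*F\otimes\cO_Y(-E)\in D^{\leq0}(Y)$. Finally $\pi_*i_*=f_*$ has cohomological
dimension at most $2$. So $\pi_*\cT^{\leq0}\subset D^{\leq2}(X)$ by
\eqref{triangle} and induction. This proves 3).
\end{proof}

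\begin{theo}\label{positive}
Let $X$ be a reduced scheme.

a) If $X$ is Du Bois, there is a closed subset $N$ of codimension at least $4$
such that every smooth poset scheme satisfying descent over $X$ is a
localization over $X\setminus N$.

b) If $X$ has a localization by a smooth poset scheme, then $X$ is Du Bois.
\end{theo}

\begin{proof}
a) Take $\pi$ and $N$ from Proposition \ref{exist-tame}. Descent gives
$\pi_*\cO_\cX=\cO_X$. So $\pi$ is a localization over $X\setminus N$ by
Proposition \ref{tilt}, and Proposition \ref{transfer}a) gives the assertion.

b) Combine Lemma \ref{loc-is-res} with Theorem \ref{lunts}.
\end{proof}

\part{Rational singularities without a localization}

In this part the base field is $\bbC$.

\section{Twisted cohomology}

\subsection{The coefficients}
By Proposition \ref{ring} in the appendix there is a noncommutative local
algebra $B=\bbC\oplus\fn$ with elements $g_1,g_2,w$ of its maximal ideal $\fn$
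such that
$$w=g_1w^3g_2\neq0.$$
Put $v=g_1w^2$, so that $w=vwg_2$. Let $\Lambda=\Mat_3(B)[s,s^{-1}]$, where $s$
has degree $1$ and commutes with $\Mat_3(B)$. Brackets denote graded
commutators. For $\{i,j,l\}=\{1,2,3\}$, multiplication of matrix units gives
\begin{align*}
v\,e_{ij}s^{-1}&=[[\,g_1e_{ij}s,\ we_{jl}s^{-1}],\ we_{lj}s^{-1}],\\
w\,e_{ij}s^{-1}&=[[-g_2e_{ij}s,\ we_{li}s^{-1}],\ ve_{il}s^{-1}].
\end{align*}
Denote the twelve nonzero elements on the left by $w_\alpha$. The identities
then read
\begin{equation}\label{system}
p_\alpha=[h_\alpha,w_{\alpha'}],\qquad w_\alpha=[p_\alpha,w_{\alpha''}],
\end{equation}
where $h_\alpha$, $p_\alpha$, $w_\alpha$ have degrees $1$, $0$, $-1$. The graph
joining each $\alpha$ to $\alpha'$ and $\alpha''$ is connected.

On $\bbP^2$ the subbundle $\cO(-1)\subset\cO^3$ defines a filtration of
$\Mat_3(\cO)$ by subbundles $\cF^m$ with $\cF^m\cF^{m'}\subset\cF^{m+m'}$.
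Namely, $\cF^m$ is everything for $m<0$ and zero for $m>1$, the bundle $\cF^0$
is the stabilizer of $\cO(-1)$, and $\cF^1=\cH om(\cO^3/\cO(-1),\cO(-1))$. If
$w_\alpha$ involves $e_{ij}$, let $q_\alpha\in\bbP^2$ be the $i$-th coordinate
point. Then
\begin{equation}\label{flags}
h_\alpha\in\cF^1(q_\alpha)\otimes\fn s,\qquad
p_\alpha\in\cF^0(q_\alpha)\otimes\fn .
\end{equation}

\subsection{Twistings}
Let $C(-)$ be the complex of global sections of the simplicial Godement
resolution \cite[II.6]{Go}. This is an exact functor which computes cohomology,
has associative cup products, and is compatible with pullback. Let $Z$ be a
proper scheme with a morphism $\lambda:Z\to\bbP^2$. For a coherent sheaf $\cJ$
on $Z$ put
$$\fg(\cJ)=\bigoplus_{m\leq1}C(\cJ\otimes\lambda^*\cF^m)\otimes\fn s^m
\ \subset\ C(\cJ)\otimes\Lambda .$$
If $\cJ$ is an ideal, this is a DG algebra without unit, with the Koszul sign
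rule.

\begin{defi}
Let $\cI$ be the nilradical of $\cO_Z$. A {\rm twisting} on $(Z,\lambda)$ is an
element $\mu\in\fg(\cI)$ of degree $1$ with $d\mu+\mu^2=0$.
\end{defi}

Twistings pull back along morphisms over $\bbP^2$.

\begin{lemma}\label{lift}
Let $\cJ\subset\cI$ be an ideal with $\cI\cJ=0$. Let $\nu$ be a twisting on the
subscheme defined by $\cJ$, and let $\tilde\nu\in\fg(\cI)$ be any lift of degree
$1$. Then $\nu$ extends to a twisting on $Z$ if the class of
$d\tilde\nu+\tilde\nu^2$ vanishes in
$$H^2\fg(\cJ)=\bigoplus_{m\leq1}H^{2-m}(Z,\cJ\otimes\lambda^*\cF^m)
\otimes\fn s^m .$$
\end{lemma}

\begin{proof}
The element $\theta=d\tilde\nu+\tilde\nu^2$ lies in $\fg(\cJ)$, and
$d\theta=\theta\tilde\nu-\tilde\nu\theta=0$. If $\theta=d\epsilon$ with
$\epsilon\in\fg(\cJ)$, then $\tilde\nu-\epsilon$ is a twisting.
\end{proof}

No group $H^0$ occurs in this obstruction. This is the purpose of the
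filtration $\cF$.

Given a twisting $\mu$ and a bounded complex $G$ of coherent sheaves on $Z$, we
define a right DG $\Lambda$-module
$$\Phi(G)=(C(G)\otimes\Lambda,\ d+\mu).$$

\begin{lemma}\label{nakayama}
a) If $G\to G'$ induces an isomorphism on hypercohomology, then
$\Phi(G)\to\Phi(G')$ is a quasi-isomorphism. In particular $\Phi$ defines a
functor on $D^b(Z)$.

b) Let $Z'\to Z$ be a morphism of proper schemes inducing an isomorphism on
$H^\bullet(\cO)$, and pull $\mu$ back to $Z'$. Then
$\Phi(\cO_Z)\to\Phi(\cO_{Z'})$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
In either case let $M$ be the cone. Since $\mu$ vanishes modulo $\fn$, the
hypothesis says that $M/M\fn$ is acyclic. The powers of the nilradicals give a
finite filtration of $M$ with quotients $V\otimes\Lambda$, where $V$ is a
complex of vector spaces with finite-dimensional cohomology. So $M$ is homotopy
equivalent to a DG module $M'$ which is free of finite rank as a graded module.
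The module $M'/M'\fn$ is acyclic over the graded semisimple algebra
$\Mat_3(\bbC)[s,s^{-1}]$, hence contractible. Lift a contraction to a
$\Lambda$-linear map $h$ on $M'$. The endomorphism $dh+hd$ is given by a matrix
over $B$ which is the identity modulo $\fn$, so it is invertible. Hence $M'$ is
acyclic.
\end{proof}

For a smooth variety $T$ let $R(T)=\Spec(\cO_T\oplus\omega_T)$ be the split
square-zero extension. We call it the {\it ribbon} on $T$. A twisting on
$R(\bbP^2)$ is a cocycle in $C(\omega_{\bbP^2})\otimes\Lambda$. We call it
{\it essential} if its class in $H^2(\omega_{\bbP^2})\otimes\Lambda^{-1}$ is
nonzero.

\begin{lemma}\label{essential}
For an essential twisting on $R=R(\bbP^2)$ and a closed point $r\in R$, the map
$H^\bullet\Phi(\cO_R)\to H^\bullet\Phi(\bbC_r)=\Lambda$ is not surjective.
\end{lemma}

\begin{proof}
It factors through $H^\bullet\Phi(\cO_{\bbP^2})=\Lambda$. The connecting map to
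$H^\bullet\Phi(\omega_{\bbP^2})=H^2(\omega_{\bbP^2})\otimes\Lambda$ sends $1$ to
the class of $(d+\mu)1=\mu$.
\end{proof}

\section{From thin schemes to isolated singularities}

\begin{defi}
A scheme is {\rm thin} if \'etale locally it is defined in some $\bbA^N$,
$N\geq4$, by an integrally closed monomial ideal which contains $N-3$
nonconstant monomials in pairwise disjoint sets of variables, at most one of
which is not squarefree.
\end{defi}

\begin{lemma}\label{divisor}
Let $Z$ be a thin projective scheme, $\lambda:Z\to\bbP^2$ a morphism, and
$n\geq4$. There are a smooth projective $n$-fold $A$ over $\bbP^2$, an
effective divisor $D\subset A$ with normal crossing support, and a morphism
$\rho:D\to Z$ over $\bbP^2$ with $\rho_*\cO_D=\cO_Z$.
\end{lemma}

\begin{proof}
Embed $Z$ over $\bbP^2$ in $P=\bbP^2\times\bbP^{N-2}$ with $N$ large, and let
$I$ be its ideal. The condition in the definition survives adding new variables
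to both the ambient space and the ideal. So $I$ satisfies it in suitable
\'etale coordinates on $P$. Let $\rho:\tilde P\to P$ be a log resolution of $I$,
with $I\cO_{\tilde P}=\cO(-\tilde D)$. We claim that
\begin{equation}\label{vanishing}
\rho_*\cO(-\tilde D)=I,\qquad
\cO_P\stackrel{\sim}{\to}\rho_*\cO(m\tilde D)\quad(0\leq m\leq N-4).
\end{equation}

The first assertion is \'etale local, and by the projection formula it does not
depend on the resolution. On a toric resolution the globally generated bundle
$\cO(-\tilde D)$ has no higher cohomology \cite[3.5]{Fu}, and its sections form
the integral closure of $I$.

For the second assertion, add the exponent vectors of $N-4$ squarefree
monomials from the definition and a small positive multiple of the exponent
vector of the last one. The sum is at most $(1,\dots,1)$. By Howald's theorem
\cite[9.3.27]{La} the log canonical threshold of $I$ exceeds $N-4$. So the
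multiplier ideal of $I^m$ is trivial, and local vanishing \cite[9.4.A]{La} gives
$\rho_*\cO(K_{\tilde P/P}-m\tilde D)=\cO_P$. Now apply Grothendieck duality.

Choose a line bundle $\cH$ on $P$ with $I\otimes\cH$ globally generated. Let $A$
be the intersection of $N-n$ general members of the free linear system
$|\rho^*\cH(-\tilde D)|$, and put $D=\tilde D\cap A$. By Bertini's theorem $A$
is smooth and $D$ has normal crossing support. The Koszul resolution of $\cO_D$
on $\tilde D$ consists of $\cO_{\tilde D}$ and of sums of the sheaves
$\cO_{\tilde D}(m\tilde D)\otimes\rho^*\cH^{-m}$ with $1\leq m\leq N-n$. By
\eqref{vanishing} the functor $\rho_*$ sends the first to $\cO_Z$ and the others
to zero.
\end{proof}

\begin{defi}
A {\rm test scheme} is a connected thin projective scheme $Z$ with
$H^{>0}(Z,\cO_Z)=0$, together with morphisms $\lambda:Z\to\bbP^2$ and
$\tau:Z\to\bbP^1$ and a twisting $\mu$, such that a general fiber of $\tau$ is
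$R(\bbP^2)$ and $\mu$ is essential on it.
\end{defi}

\begin{prop}\label{singularity}
If a test scheme exists, then for every $n\geq4$ there is a variety $X$ as in
Theorem \ref{B}.
\end{prop}

\begin{proof}
Take $A$, $D$, $\rho$ from Lemma \ref{divisor}, and write $\lambda$ also for the
morphism $A\to\bbP^2$. Then $D$ is connected and $H^{>0}(D,\cO_D)=0$. We may
assume that $A$ is connected.

\medskip\noindent{\bf Step 1. The singularity.}
Let $\cI$ be the nilradical of $\cO_D$. By Serre vanishing there is a very ample
line bundle $\cL$ on $A$ such that $\cL(D)$ is very ample and
\begin{equation}\label{serre}
H^{>0}\big(D,\ \cI^r/\cI^{r+1}\otimes\lambda^*\cF^m\otimes\cL^l\big)=0
\qquad\text{for all $r\geq0$, all $m$, and $l\geq1$.}
\end{equation}
Taking $m=-1$ we get $H^{>0}(D,\cL^l)=0$. Let $H\in|\cL(D)|$ be general, and let
$s_D$, $s_H$ be the equations of $D$, $H$. Define
$$Y=\{s_D=z\,s_H\}\subset\Spec_A\Sym\cL,$$
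where $z$ is the tautological section of $\cL^{-1}$. The variety $Y$ is smooth
where $z\neq0$. At a singular point it has the local equation
$z\,s_H=\text{monomial}$, so it has normal toric, hence rational, singularities.

Put $D_l=\{z^l=0\}\subset Y$. Then $D_1=D$, and the ideal of $D_l$ in $D_{l+1}$
is $\cL^l|_D$. Since $\cL$ is very ample, the morphism
$$\pi:Y\to X=\Spec H^0(Y,\cO_Y)$$
is proper, contracts $D$ to a point $o$, and is an isomorphism elsewhere. We
have $H^{>0}(\cO_{D_l})=0$ for all $l$, so $\pi_*\cO_Y=\cO_X$ by the theorem on
formal functions. Thus $X$ has rational singularities and is smooth outside $o$.

\medskip\noindent{\bf Step 2. The morphism $\pi$ is not a localization.}
Filter the ideal of $D_l$ in $D_{l+1}$ by the sheaves $\cI^r\otimes\cL^l$. Lemma
\ref{lift} and \eqref{serre} show that $\rho^*\mu$ extends to compatible
twistings on all $D_l$. Hence $\Phi$ is defined on the bounded derived category
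of coherent sheaves on $Y$ supported on $D$. This is the full subcategory of
$D^b(Y)$ of complexes supported on $D$.

Let $R$ be a general fiber of $\tau$ and $R'=\rho^{-1}(R)$. These are Cartier
divisors in $Z$ and $D$, so $\rho_*\cO_{R'}=\cO_R$. Fix a closed point
$r\in R'$. By Lemmas \ref{nakayama}b) and \ref{essential} the map
\begin{equation}\label{not-onto}
H^\bullet\Phi(\cO_{R'})\to H^\bullet\Phi(\bbC_r)
\end{equation}
is not surjective.

Since $H^0(\cO_{R'})=\bbC$, the section $1$ defines a morphism
$\bbC_o\to\pi_*\cO_{R'}$. Suppose that $\pi$ is a localization. Then the adjoint
morphism factors as $\pi^*\bbC_o\to G\to\cO_{R'}$ through an approximation. The
complex $G$ is supported on $D$, because $\pi_*G=\bbC_o$. The composition
$G\to\cO_{R'}\to\bbC_r$ is an isomorphism on hypercohomology. By Lemma
\ref{nakayama}a) the map \eqref{not-onto} is then surjective, a contradiction.

\medskip\noindent{\bf Step 3. Other poset schemes.}
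By Proposition \ref{transfer}b) it remains to show that $\pi$ satisfies descent.
By \eqref{blowup} it suffices to show that $\bbH(T\times D)=\bbH(T)$ for every
scheme $T$. Passing to a hyperresolution we may assume that $T$ is smooth. Then
$T\times D_\red$ has normal crossings, so we need $H^{>0}(\cO_{D_\red})=0$. By
Hodge theory $H^i(D,\bbC)\to H^i(\cO_{D_\red})$ is surjective. It factors
through $H^i(\cO_D)$, which vanishes for $i>0$. (This last argument is classical;
see \cite[Section 2]{MS}.)
\end{proof}

\section{Construction of a test scheme}

We first construct a scheme $Z_0$ on which the equation $d\mu+\mu^2=0$ reduces
to the system \eqref{system}. We then make it thin by a blowup, and finally kill
the cohomology of its reduction.

\subsection{The components}

\begin{lemma}\label{cap}
Let $V$ be a smooth projective rational variety of dimension $m+1\geq2$. Let $T$
and $P\simeq\bbP^m$ be disjoint smooth connected divisors, and put
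$L=\omega_V(T+P)$. Then the restriction maps
$H^\bullet(V,L)\to H^\bullet(T,\omega_T)$ and $H^m(V,L)\to H^m(P,\omega_P)$ are
isomorphisms.
\end{lemma}

\begin{proof}
The bundle $L(-T)$ is Serre dual to $\cO(-P)$, which has no cohomology. This
gives the first assertion, and shows that $H^m(V,L)$ is one-dimensional. The
second map is surjective because $H^{m+1}(\omega_V(T))=0$.
\end{proof}

We use three such varieties. In each of them $P$ is the exceptional divisor over
a point outside $T$.
\begin{itemize}
\item $V_1$ is the blowup of $\bbP^2$ at a point, and $T=T_1$ is a line.
\item $V_2$ is the blowup of $\bbP^3$ at a point, and $T=T_2$ is a smooth
quadric.
\item $Q$ is the blowup of $\bbP^3$ at a point and along a line, and $T=K$ is
the strict transform of a smooth quartic containing this line. The exceptional
divisor $F_Q$ over the line meets $K$ transversally in a curve
$\Theta_K\simeq\bbP^1$. Note that $L|_K=\omega_K\simeq\cO_K$.
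\end{itemize}

The quartic will produce the first bracket in \eqref{system}. The second comes
from the following quotient of Borcea--Voisin type.

\begin{lemma}\label{threefold}
There is a smooth projective rationally connected threefold $S$ with a line
bundle $L$, a smooth divisor $F_S$ with $L^2(F_S)\simeq\omega_S$, and pairwise
disjoint subvarieties $T_1\simeq\bbP^1$, $T_2\simeq\bbP^1\times\bbP^1$,
$\Theta_S\simeq\bbP^2$, such that:

a) $H^\bullet(S,L)$ has a basis $\eta\in H^1$, $\zeta\in H^2$, and the image of
$\eta\zeta$ in $H^3(S,\omega_S)$ is nonzero;

b) $L|_{T_m}\simeq\omega_{T_m}$, and $H^m(S,L)\to H^m(T_m,\omega_{T_m})$ is an
isomorphism for $m=1,2$;

c) $F_S$ meets $T_1$ and $T_2$ transversally, in three points and in a smooth
curve of bidegree $(3,3)$;

d) $\Theta_S$ is disjoint from $F_S$, and
$L(\Theta_S)|_{\Theta_S}\simeq\cO(-2)$;

e) some ample line bundle on $S$ restricts to a power of $\cO(1,1)$ on $T_2$.
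\end{lemma}

\begin{proof}
Let $C_1\to\bbP^1$ be the cyclic triple cover branched at three points
$\{\psi=0\}$. Let $C_2\to\bbP^1\times\bbP^1$ be the cyclic triple cover branched
along a smooth curve $\{\varphi=0\}$ of bidegree $(3,3)$. Both have trivial
canonical bundle. Let the cyclic group of order $3$ act with weight $1$ on
$\sqrt[3]{\psi}$ and $\sqrt[3]{\varphi}$. The summands of weight $j=0,1,2$ of the
two structure sheaves are $\cO(-j)$ and $\cO(-j,-j)$. So
$H^\bullet(\cO_{C_1\times C_2})$ has a basis $1,\eta,\zeta,\eta\zeta$ of degrees
$0,1,2,3$ and weights $0,2,2,1$.

The fixed locus in $C_1\times C_2$ is a smooth curve, and the group acts on its
normal bundle by scalars. Let $\tilde S$ be its blowup, with exceptional divisor
$\tilde F$. The quotient $p:\tilde S\to S_0$ is a cyclic triple cover of a smooth
threefold, branched along a smooth divisor $F_S$. Write
$p_*\cO=\cO\oplus M_0\oplus L_0$ according to the weights $0,1,2$. Then
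$H^\bullet(L_0)=\langle\eta,\zeta\rangle$ and
$H^\bullet(M_0)=\langle\eta\zeta\rangle$, and multiplication identifies $M_0$
with $L_0^2(F_S)$. Both $M_0$ and $\omega_{S_0}$ pull back to $\cO(-\tilde F)$.
So the nonzero map $M_0\to\omega_{S_0}$ given by Serre duality is an
isomorphism.

Choose fixed points $c_m\in C_m$. The strict transforms of $C_1\times\{c_2\}$ and
$\{c_1\}\times C_2$ are disjoint, invariant, transversal to $\tilde F$, and
isomorphic to $C_1$ and $C_2$. Let $T_1$, $T_2$ be their images. Over $T_m$ the
cover $p$ is the original cover $C_m\to T_m$, which gives b) and c). For e) take
$\cO(l,l,l)(-F_S)$ with $l\gg0$, using the natural morphism
$S_0\to(\bbP^1)^3$. Its pullback under $p$ is ample.

The function field of $S_0$ is $\bbC(y_1,y_2,y_3,r)$, where
$r^3\psi(y_1)=\varphi(y_2,y_3)$. In the variables $r,ry_1,y_2$ this is the
equation of a smooth cubic surface over $\bbC(y_3)$. So $S_0$ is rationally
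connected \cite{GHS}.

Finally let $S$ be the blowup of $S_0$ at a general point, $\Theta_S$ the
exceptional divisor, and $L=L_0(\Theta_S)$. Then $L^2(F_S)=\omega_S$. The maps
$H^\bullet(L_0)\to H^\bullet(L)$ and
$H^\bullet(\omega_{S_0})\to H^\bullet(\omega_S)$ are isomorphisms. So the
properties above persist, and d) holds.
\end{proof}

\subsection{The scheme $Z_0$}
For each of the twelve indices $\alpha$ take a variety
$H_\alpha=\bbP^2\times\bbP^1$ with the line bundle
$L=\omega_{\bbP^2}\boxtimes\cO$. We call the planes $\bbP^2\times\{pt\}$
{\it slices}. All slices chosen below are distinct. Take also copies $Q_\alpha$,
$S_\alpha$, $V_{1\alpha}$, $V_{2\alpha}$ of the varieties above, which together
form the {\it gate} $\alpha$. We glue along the solid lines of the diagram
$$
\begin{array}{ccccccccc}
H_{\alpha'}&\text{---}&Q_\alpha&\dashrightarrow&V_{1\alpha}&\text{---}&
S_\alpha&\dashrightarrow&H_\alpha\\
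&&&&&&|&&\\
&&&&H_{\alpha''}&\text{---}&V_{2\alpha}&&
\end{array}
$$
That is, $V_{m\alpha}$ is glued to $S_\alpha$ along $T_m$, and the planes $P$ of
$Q_\alpha$ and $V_{2\alpha}$ are glued to slices of $H_{\alpha'}$ and
$H_{\alpha''}$. In addition we glue one more copy $H_*$ of $\bbP^2\times\bbP^1$
along a slice to one of the $H_\alpha$. Call the resulting reduced scheme $E$. It
has one connected component $E_\alpha\supset H_\alpha$ for each $\alpha$. The
line bundles $L$ restrict to the canonical bundle on every double locus, so they
glue to a line bundle $L$ on $E$.

Lemmas \ref{cap} and \ref{threefold} and the Mayer--Vietoris sequence show that
$H^\bullet(E,L)$ has a basis
$$\xi_\alpha\in H^0,\qquad\eta_\alpha\in H^1,\qquad\zeta_\alpha\in H^2$$
with the following properties. The classes $\xi_\alpha$ and $\eta_\alpha$ come
from the subsheaves of sections supported on $Q_\alpha$ and on
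$V_{1\alpha}\cup S_\alpha\cup V_{2\alpha}$ respectively. The class $\xi_\alpha$
is nonzero on the quartic $K_\alpha\subset Q_\alpha$. The class $\eta_\alpha$ is
nonzero on $S_\alpha$ and on the line $P\subset V_{1\alpha}$. The class
$\zeta_\alpha$ lives on $E_\alpha$. It is nonzero on every slice and on every
copy of $K$ or $S$ contained in $E_\alpha$.

Define a Cartier divisor $F\subset E$, transversal to the double loci, as
follows. On $S_\alpha$ it is $F_S+\Theta_S$, on $Q_\alpha$ it is $F_Q$, and on
$H_\alpha$ and $H_*$ it is empty. On $V_{m\alpha}$ it is a smooth cubic
hypersurface which is disjoint from $P$ and cuts out $F_S\cap T_m$. Let
$W\subset E$ be the disjoint union of all $S_\alpha$ and $K_\alpha$. Let
$\Theta\subset W$ be the union of all copies of $\Theta_S$ and $\Theta_K$. Then
$$L^2(F)|_W\simeq\omega_W(\Theta).$$

Let $\sigma$ be a local equation of $F$, let $t$ be a local generator of $L$,
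and let $u$ be the generator $t^2/\sigma$ of $L^2(F)$. Consider
$$\bbV=\{t^2=\sigma u\}\subset\Spec_E\Sym(L\oplus L^2(F)),$$
and let $Z'\subset\bbV$ be defined by the ideal $u\cdot(t,u,I_W)$. Thus
$$\cO_{Z'}=\cO_E\oplus L\oplus\omega_W(\Theta),$$
and the only nonzero product in the nilradical is
$L\otimes L\to\omega_W\subset\omega_W(\Theta)$.

The ideal $I_\Theta\oplus L\oplus\omega_W$ defines the ribbon
$R(\Theta)\subset Z'$. The scheme $Z'$ also contains the ribbons on the slices
and on the lines $P\subset V_{1\alpha}$. We now glue along the dashed arrows. In
the gate $\alpha$ we identify $R(\Theta_K)$ with the ribbon on
$P\subset V_{1\alpha}$, and $R(\Theta_S)$ with the ribbon on a slice of
$H_\alpha$. The identified ribbons have disjoint open neighborhoods, so the
result is a proper scheme $Z_0$. It is connected.

We regard sheaves on $E$ as sheaves on $Z_0$. The nilradical $\cI_0$ of $Z_0$
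consists of the pairs in $L\oplus\omega_W(\Theta)$ whose entries have the same
image in $\omega_\Theta$. So we have an extension
\begin{equation}\label{extension}
0\to\omega_W\to\cI_0\to L\to0,\qquad\cI_0\cdot\omega_W=0 .
\end{equation}
It is the pullback of the residue sequence
$0\to\omega_W\to\omega_W(\Theta)\to\omega_\Theta\to0$ under the restriction of
$L$ to the lines and slices just used.

Define $\lambda:Z_0\to\bbP^2$ to be the constant $q_\alpha$ on the gate $\alpha$.
On $H_\alpha$ and $H_*$ let it factor through morphisms $\bbP^1\to\bbP^2$ which
take the required values at the finitely many glued slices. Define
$\tau:Z_0\to\bbP^1$ to be the projection on $H_*$ and constant elsewhere.

\begin{prop}\label{Z0}
We have $H^{>0}(Z_0,\cI_0)=0$. There is a twisting on $(Z_0,\lambda)$ which is
essential on a general fiber of $\tau$.
\end{prop}

\begin{proof}
The higher cohomology of $\omega_W$ is the sum of the lines
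$H^2(K_\alpha,\omega)$ and $H^3(S_\alpha,\omega)$. The connecting map of the
residue sequence is an isomorphism in the top degree on each component of $W$.
So if $\delta$ is the connecting map of \eqref{extension}, then
$\delta\eta_\alpha$ generates $H^2(K_\alpha,\omega)$ and $\delta\zeta_\alpha$
generates $H^3(S_\alpha,\omega)$. This proves the first assertion.

Since $\lambda$ is constant on the gates, \eqref{flags} shows that for any
scalars $c_\alpha,c'_\alpha$ the sum
$$\sum_\alpha\big(c_\alpha\,\xi_\alpha\otimes h_\alpha+
c'_\alpha\,\eta_\alpha\otimes p_\alpha+\zeta_\alpha\otimes w_\alpha\big)$$
is a class in $H^1\fg(L)$. A cocycle $\nu$ representing it is a twisting modulo
$\omega_W$. Its obstruction in Lemma \ref{lift} is $\delta\nu+\nu^2$, where the
square is computed on $W$. The obstruction group is
$$\bigoplus_\alpha\Big(H^2(K_\alpha,\omega)\otimes\cF^0(q_\alpha)\otimes\fn
\ \oplus\ H^3(S_\alpha,\omega)\otimes\Mat_3(\fn)s^{-1}\Big).$$
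The only basis classes which are nonzero on $K_\alpha$ are $\xi_\alpha$ and
$\zeta_{\alpha'}$. On $S_\alpha$ they are $\eta_\alpha$ and $\zeta_{\alpha''}$.
So the two components of the obstruction are
\begin{gather*}
c'_\alpha\,\delta\eta_\alpha\otimes p_\alpha+
c_\alpha\,\xi_\alpha\zeta_{\alpha'}\otimes[h_\alpha,w_{\alpha'}],\\
\delta\zeta_\alpha\otimes w_\alpha+
c'_\alpha\,\eta_\alpha\zeta_{\alpha''}\otimes[p_\alpha,w_{\alpha''}].
\end{gather*}
In each line the two cohomology classes are nonzero elements of the same
one-dimensional space. By \eqref{system} we can choose $c'_\alpha$ so that the
second line vanishes, and then $c_\alpha$ so that the first does. Hence $\nu$
extends to a twisting. Its class on a general slice of $H_*$ is a nonzero
multiple of some $w_\alpha$.
\end{proof}

\subsection{The scheme $Z_1$}
The blowup of $\bbV$ along the ideal $(t,\sigma)$ has two charts:
$$\cO_E[x],\ \ t=x\sigma,\ u=x^2\sigma;\qquad\qquad
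\cO_E[y,u]/(\sigma-uy^2),\ \ t=uy .$$
Let $\gamma:Z''\to Z'$ be the preimage of $Z'$. Its ideal in these charts is
$x^2\sigma\cdot(x\sigma,I_W)$ and $u\cdot(u,I_W)$. Its reduction is $E\cup F'$,
where $F'\to F$ is a $\bbP^1$-bundle attached along the section $x=0$. The
opposite section $y=0$ has normal bundle $L(F)|_F$.

Over $\Theta$ the equation $y=0$ defines a copy of $R(\Theta)$ in $Z''$. The
other ribbons used above lie outside $F$, where $\gamma$ is an isomorphism. So we
can make the same identifications on $Z''$ as on $Z'$. We get a proper connected
scheme $Z_1$ and a morphism $\gamma:Z_1\to Z_0$. We pull back $\lambda$, $\tau$
and the twisting. Let $\cI_1$ be the nilradical of $Z_1$.

Let $E^+\subset(Z_1)_\red$ be the union of $E$ and of the parts $\Theta_S'$,
$F_Q'$ of $F'$ lying over the copies of $\Theta_S$, $F_Q$. The components of
$E^+$ are smooth and rationally connected. They meet two at a time, along
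pairwise disjoint smooth rational varieties. The rest of $(Z_1)_\red$ is a
$\bbP^1$-bundle attached to $E^+$ along a section.

\begin{lemma}\label{Z1}
The scheme $Z_1$ is thin, $H^{>0}(Z_1,\cI_1)=0$, and $(Z_1)_\red$ is projective.
\end{lemma}

\begin{proof}
\'Etale locally $E$ is a union of at most two proper coordinate subspaces of
$\bbA^4$, and $W$ is a coordinate subspace or is empty. Moreover $\sigma$ is
either $1$ or a coordinate which does not occur in the generators of $I_E$ and
$I_W$. Away from the identified ribbons $Z_1$ is therefore given in $\bbA^5$ by
$$(I_E,x^2\sigma)\cap(I_W,x^3\sigma^2)\qquad\text{or}\qquad
(I_E,u)\cap(I_W,u^2).$$
Along the identified planes and lines it is given in $\bbA^5$ by
$$(by,u^2)\qquad\text{and}\qquad(b,au,u^2)\cap(a,y,u^2)$$
respectively. Here $a$ is the equation of $K$ in $Q$, and $b$ is the equation of
the slice or of $P\subset V_1$. Each of the four ideals is an intersection of
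ideals generated by some coordinates and a power of one more coordinate. So it is
integrally closed. Each contains a squarefree monomial (a generator of $I_E$, or
$by$) and a monomial in other variables ($x^3\sigma^2$ or $u^2$). So $Z_1$ is
thin.

On $Z''$ the ideal $(u)$ is the pullback of $\omega_W(\Theta)$ to the union of $W$
and the $\bbP^1$-bundle over $F\cap W$. Its direct image is $\omega_W(\Theta)$.
The quotient of the nilradical by $(u)$ is $(x\sigma)/(x^2\sigma)=L$. So
$\gamma_*$ takes the nilradical of $Z''$ to that of $Z'$. The identifications
replace both nilradicals by kernels of compatible surjections onto
$\omega_\Theta$. Hence $\gamma_*\cI_1=\cI_0$, and Proposition \ref{Z0} gives the
vanishing.

For projectivity it suffices to find ample $\bbQ$-divisor classes on the
components of $E^+$ which agree on the double loci. Indeed, the class then
extends to the rest of $F'$ as the pullback plus a small multiple of the section
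$y=0$. In each gate start with the class of Lemma \ref{threefold}e) on $S$. It
extends to ample classes on $V_1$, $V_2$ and $\Theta_S'$. An ample class on
$Q\cup F_Q'$ can be rescaled to agree with it on the line $P\subset V_1$.

The gate is attached to the varieties $H_\beta$ along three planes. Their normal
bundles in $Q$, $V_2$, $\Theta_S'$ are $\cO(-1)$, $\cO(-1)$, $\cO(-2)$. Adding a
positive multiple of such a plane to an ample class lowers the degree on the
plane. The class is nef when this degree reaches zero, so it is ample as long as
the degree is positive. We can thus make the degrees on all these planes equal,
and finish with product classes on the $H_\beta$ and $H_*$.
\end{proof}

\subsection{Filling the loops}
By Mayer--Vietoris the cohomology of the structure sheaf of $(Z_1)_\red$ is the
cohomology of the dual graph of $E^+$. It remains to kill its $H^1$.

\begin{prop}\label{test}
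A test scheme exists.
\end{prop}

\begin{proof}
\noindent{\bf Step 1. A curve carrying the loops.}
On each surface $V_{1\alpha}$ take a general ruling, and mark the two points
where it meets the double loci. On each of the other double loci of $E^+$, except
the one in $H_*$, mark a general point. In each three-dimensional component of
$E^+$ other than $H_*$ choose a smooth rational curve through its marked points.
By rational connectedness we can take these curves as free as we like, and
general among their deformations fixing the marked points
\cite[II.3, IV.3.9]{Ko1}. They then have general tangent directions at the marked
points. They are transversal to the double surfaces, to $F$, to the quartics $K$
and to the preimages of $\Theta_K$ in $F_Q'$. Outside the marked points they avoid
one another and any given subset of codimension two, in particular the double
curves and the intersections of the surfaces just listed.

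The union $\Gamma$ of all these curves is a nodal curve with smooth rational
components. Its dual graph is that of $E^+$ with the terminal vertex $H_*$
removed. So restriction gives an isomorphism
\begin{equation}\label{loops}
H^\bullet((Z_1)_\red,\cO)\stackrel{\sim}{\to}H^\bullet(\Gamma,\cO).
\end{equation}

\medskip\noindent{\bf Step 2. The filling.}
Project $\Gamma$ generically to a plane and blow up the new nodes. This embeds
$\Gamma$ in a smooth rational surface $\Sigma$. Extend $\lambda|_\Gamma$ to a
rational map $\Sigma\dashrightarrow\bbP^2$ which is regular at the nodes of
$\Gamma$. Resolving its indeterminacy does not change $\Gamma$, so we may assume
that it is a morphism.

Choose ample line bundles $\cH$ on $(Z_1)_\red$ and $\cH'$ on $\Sigma$. Let
$\Pi=\bbP(\cH|_\Gamma\oplus\cH'|_\Gamma)$. The ample bundle $\cO_\Pi(1)$ restricts
to $\cH|_\Gamma$ and $\cH'|_\Gamma$ on the two standard sections. Glue the first
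section to $\Gamma\subset Z_1$ and the second to $\Gamma\subset\Sigma$, and put
$$Z=Z_1\cup\Pi\cup\Sigma .$$
Then $Z_\red$ is projective and the nilradical of $Z$ is $\cI_1$. The morphism
$\lambda$ extends to $Z$, the morphism $\tau$ extends by a constant, and the
twisting on $Z_1$ is a twisting on $Z$. A general fiber of $\tau$ is the same as
in $Z_0$.

We have $H^\bullet(\Pi\cup\Sigma,\cO)=\bbC$. So $H^{>0}(Z_\red,\cO)=0$ by
\eqref{loops} and Mayer--Vietoris, and then $H^{>0}(Z,\cO_Z)=0$ by Lemma
\ref{Z1}. The obstruction to lifting a line bundle from $Z_\red$ to $Z$ lies in
$H^2(1+\cI_1)$, which the logarithm identifies with $H^2(\cI_1)=0$. Hence $Z$ is
projective.

\medskip\noindent{\bf Step 3. The scheme $Z$ is thin.}
Outside $Z_1$ it is a normal crossing surface, so only the points of
$\Gamma\subset Z_1$ need attention. Near such a point $Z_1$ is given by one of
the ideals $I$ in the proof of Lemma \ref{Z1}. By Step 1 the point lies on at most
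one of the listed surfaces, or it is a marked point of a double curve. The
branches of $\Gamma$ are not tangent to this surface or curve, and lie in distinct
components. So the coordinates can be chosen such that $\Gamma$ is a union of one
or two coordinate axes, and some coordinate $z$ vanishing on $\Gamma$ does not
occur in the generators of $I$. (Take $z$ along the surface or curve in question,
if there is one.)

Let $e$ be a fiber coordinate on $\Pi$. Then $Z$ is given in $\bbA^6$ by the
integrally closed monomial ideal $(I,e)\cap I_\Gamma$. It contains the two
monomials found in Lemma \ref{Z1} and the squarefree monomial $ez$.
\end{proof}

Propositions \ref{singularity} and \ref{test} together prove the following.

\begin{theo}\label{negative}
For every $n\geq4$ there is a complex affine variety of dimension $n$ with a
single singular point, which is rational, that has no localization by a smooth
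poset scheme.
\end{theo}

\part{Appendix}

\section{A local ring}

S\k{a}siada and Cohn \cite{SC} showed that a relation $x=yx^2y$ in a radical ring
does not force $x=0$. We need a variant, for which we give a direct proof.

\begin{prop}\label{ring}
There is a local algebra $B=\bbC\oplus\fn$ with elements $g_1,g_2,w$ of its
maximal ideal $\fn$ such that $w=g_1w^3g_2\neq0$.
\end{prop}

\begin{proof}
Consider the affine transformations of the real line
$$g_1(t)=(t+1)/5,\qquad g_2(t)=5t+1,\qquad w(t)=t+1 .$$
They satisfy $w=g_1w^3g_2$. Each maps $[0,\infty)$ into $(0,\infty)$, so no
nonempty product of them is the identity. They generate a solvable, hence
amenable, group. Choose a F{\o}lner sequence in it, that is, finite subsets
$\Omega_l$ with $|g\Omega_l\setminus\Omega_l|/|\Omega_l|\to0$ for every element
$g$ of the group.

Let each of the three generators $g$ act on $\bbC^{\Omega_l}$ by sending the basis
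vector $e_h$ to $e_{gh}$ if $gh\in\Omega_l$, and to zero otherwise. A product of
$|\Omega_l|$ such operators is zero, since otherwise some basis vector would be
visited twice. So they generate a nilpotent algebra $\fn_l$ without unit. The
algebra $\bbC\oplus\prod_l\fn_l$ is local, because an element of
$1+\prod_l\fn_l$ can be inverted in each component.

The sequences in $\prod_l\fn_l$ whose ranks are $o(|\Omega_l|)$ form a two-sided
ideal. Let $B$ be the quotient by it. By the F{\o}lner condition the operators $w$
and $g_1w^3g_2$ agree on all but $o(|\Omega_l|)$ basis vectors, while the rank of
$w$ is $(1-o(1))|\Omega_l|$. So $w=g_1w^3g_2\neq0$ in $B$.
\end{proof}

\end{document}
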